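# Two-phase free boundary problems without the Alt–Caffarelli–Friedman formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that viscosity solutions of two-phase problems with jump condition $u_\nu^+=G(u_\nu^-,x)$ are Lipschitz. This holds in every dimension, for every homogeneous uniformly elliptic operator with Hölder coefficients and bounded sources, and for every unbounded $G$ in Caffarelli's class. We also classify two-phase blow-ups and global solutions without assuming concavity. An example shows that both results fail for general nonhomogeneous operators, even when $G$ is linear. For rotation invariant operators, including the $p$-Laplacian and the Pucci operators, we prove a two-point Alt–Caffarelli–Friedman inequality with rigidity, and the Friedland–Hayman inequality.

## 1. Introduction

Consider the problem
$$
F(D^2u,x)=f\ \text{ in }\{u>0\}\cup\{u\le0\}^\circ,\qquad u_\nu^+=G(u_\nu^-,x)\ \text{ on }\Gamma(u)=\partial\{u>0\}. \tag{1}
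$$
De Silva, Ferrari and Salsa [DFS1, DFS2], extending Caffarelli [C], proved that flat free boundaries of *Lipschitz* solutions are $C^{1,\gamma}$. To apply this theory, one needs to know that solutions are Lipschitz and that two-phase blow-ups are flat. For the Laplacian, both facts come from the Alt–Caffarelli–Friedman (ACF) formula [ACF]. Its extensions [CJK, MP] require linear operators in divergence form. Lipschitz continuity is therefore a hypothesis in [DFS1, Theorems 1.3–1.4], and the fully nonlinear case is listed as open in [DFS3].

The best previous results beyond the ACF setting are, to my knowledge, the following.

- De Silva and Savin [DS1] proved the Lipschitz estimate when $G(t)$ behaves like $t$ at infinity, or like $c_0t$ if $F$ is homogeneous. In this regime the jump disappears for large gradients.
- De Silva and Savin [DS2] classified global Lipschitz two-phase solutions for homogeneous $F$ that are *concave or convex*, and for equations of $p$-Laplace type.
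- Caffarelli, De Silva and Savin [CDS] treated general jump conditions in *dimension two*.
- For the $p$-Laplacian, Lipschitz continuity is known for minimizers [DK], and for viscosity solutions when $\partial_tG\to1$ and further conditions hold [FL]. Ferrari and Lederman note in [FL] that no ACF-type formula is known for $p\ne2$.

See also [NST] for singularly perturbed equations.

### Setting

Let $\mathcal M^\pm$ be the Pucci operators with constants $0<\lambda\le\Lambda$. Fix $\alpha\in(0,1)$, $K\ge0$ and $N\ge1$. We assume:

- **(F1)** $\mathcal M^-(P)\le F(M+P,x)-F(M,x)\le\mathcal M^+(P)$.
- **(F2)** $F(tM,x)=tF(M,x)$ for $t\ge0$.
- **(F3)** $|F(M,x)-F(M,y)|\le K|x-y|^\alpha\|M\|$.
- **(G1)** $G(\cdot,x):(0,\infty)\to(0,\infty)$ is continuous, strictly increasing and unbounded, and $t^{-N}G(t,x)$ is nonincreasing in $t$.
- **(G2)** $|G(t,x)-G(t,y)|\le K|x-y|^\alpha G(t,y)$.

For example, $G(t)=1+t^2$ and $G(t)=\log(2+t)$ are allowed.

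A *test function with slopes* $(a,b)$ at $z$ is a function $a\phi^+-b\phi^-$, where $a,b>0$, $\phi\in C^2$, $\phi(z)=0$ and $|\nabla\phi(z)|=1$. A continuous function $u$ is a *solution* if:

- **(E)** $|F(D^2u,x)|\le K(1+|\nabla u|+\|D^2u\|^{1-\alpha})$ in $\{u\ne0\}$, understood as two viscosity inequalities.
- **(B)** If a test function with slopes $(a,b)$ touches $u$ at a zero $z$ from below, then $a\le G(b,z)$. If it touches from above, then $a\ge G(b,z)$.

Condition (E) covers Isaacs equations with Hölder leading coefficients and bounded drifts and sources.

Viscosity solutions of (1) in the usual sense are solutions in this sense. On $\Gamma(u)$, (B) is the definition in [DS2]. It follows from the definition in [DFS1] by replacing $\phi$ with $\phi\pm L\phi^2$, for large $L$, and slightly changing the slopes. At a zero interior to $\{u\le0\}$, a solution of (1) is differentiable with zero gradient, so (B) is vacuous.

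### Results

**Theorem A.** *If $u\in C(\overline B_1)$ is a solution, then $\operatorname{Lip}(u;B_{1/2})\le C$. The constant depends only on $n,\lambda,\Lambda,\alpha,K,N$, $G(\cdot,0)$ and $\|u\|_\infty$.*

A *blow-up* at a zero $x_0$ is a locally uniform limit of $u(x_0+r_kx)/r_k$ with $r_k\to0$. A *two-plane function* is $a(x\cdot e)^+-b(x\cdot e)^-$ with $a,b>0$ and $|e|=1$.

**Theorem B.** *Assume also that each $G(\cdot,x)$ is $C^1$ with positive derivative.*

1. *Let $x_0$ be a zero of a solution $u$. Either $\operatorname{Lip}(u^-;B_r(x_0))\to0$ as $r\to0$, or there is $\beta>0$ such that every blow-up at $x_0$ is a two-plane function with slopes $(G(\beta,x_0),\beta)$.*
2. *Let $F$ and $G$ be independent of $x$, and let $f=0$. If $u$ is a viscosity solution of (1) in $\mathbb R^n$ with at most linear growth and $u(0)=0$, then $u\ge0$ or $u$ is a two-plane function.*

**Corollary.** *For the nondivergence problems of [DFS1, Theorems 1.3–1.4] with $G$ unbounded, Lipschitz continuity is automatic. Moreover, with no flatness assumption, $\Gamma(u)$ is $C^{1,\gamma}$ near every point $x_0\in\Gamma(u)$ at which $u^-(x)\neq o(|x-x_0|)$.*

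Homogeneity cannot be dropped.

**Theorem C.** *There is $d_0\in(0,1)$ with the following property. For each $d\in[d_0,1]$ there are a uniformly elliptic $F$ with $F(0)=0$, a constant $k>1$, and an even viscosity solution $u\in C(\mathbb R^6)$ of*
$$F(D^2u)=0,\qquad u_\nu^+=k\,u_\nu^-,$$
*such that $\sup_{B_r}u^\pm=c_\pm r^d$ for all $r>0$, with $c_\pm>0$. For $d<1$, $u$ is not locally Lipschitz. For $d=1$, it is globally Lipschitz and is not a two-plane function.*

For rotation invariant operators we obtain an inequality that involves no jump condition. Let $H(M,\nu)$, for $|\nu|=1$, satisfy (F1) and (F2) in $M$, together with
$$|H(M,\nu)-H(M,\nu')|\le\Lambda'|\nu-\nu'|\,\|M\|,\qquad H(OMO^T,O\nu)=H(M,\nu)\quad(O\in O(n)).$$
Examples are $\mathcal M^\pm$ and the normalized $p$-Laplacian $\operatorname{tr}M+(p-2)M\nu\cdot\nu$, for $1<p<\infty$.

For continuous $u$ and $\tau,s\ge0$, write $u\in\mathcal A(\tau,s)$ if
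$$\pm H\big(D^2u,\nabla u/|\nabla u|\big)\ge-\tau|\nabla u|\quad\text{in }\{\pm u>0\}$$
in the viscosity sense, tested only with gradients of norm greater than $s$. For the $p$-Laplacian, $\mathcal A(0,0)$ contains every difference $u_1-u_2$ of continuous nonnegative $p$-subharmonic functions with $u_1u_2=0$. Define
$$Q(x,y)=\frac{u^+(x)\,u^-(y)}{|x-y|^2},\qquad J(r)=\sup_{x\ne y\in B_r}Q(x,y).$$
The function $J$ is nondecreasing by definition. It also has the two other essential properties of the ACF functional.

**Theorem D.** *Let $u\in\mathcal A(0,0)$.*

1. *If $u\in C(\overline B_1)$, then $J(1/2)\le C\|u^+\|_\infty\|u^-\|_\infty$, with $C=C(n,\lambda,\Lambda,\Lambda')$.*
2. *If $u$ is defined on $\mathbb R^n$ and $J$ is a positive constant, then $u$ is a two-plane function.*
3. *If $u^\pm$ are nonzero and homogeneous of degrees $d_\pm>0$, then $d_++d_-\ge2$. Equality holds only for two-plane functions.*

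For the Laplacian, part 3 is the Friedland–Hayman inequality [FH].

**Theorem E.** *Let $u\in C(\overline B_1)$, and let $f$ be bounded and continuous in $\{u\ne0\}$. Suppose that in this set either $\Delta_pu=f$ weakly, with $1<p<\infty$, or $F(D^2u)=f$, where $F$ is rotation invariant and satisfies (F1) and (F2). Suppose that (B) holds with $G=G(b,\nabla\phi(z),z)$, where*
$$g_1(t)\le G(t,\nu,x)\le g_2(t)<\infty,\qquad g_1(t)\to\infty\ \text{ as }t\to\infty.$$
*Then $\operatorname{Lip}(u;B_{1/2})$ is bounded in terms of the operator, $g_1$, $g_2$, $\|f\|_\infty$ and $\|u\|_\infty$. At each zero of $u$, either no blow-up changes sign, or every blow-up is a two-plane function.*

We do not address singularities with one-phase blow-ups, or problems in which both the operator and the jump condition are anisotropic.

### Tools and credits

We use the doubling method of Ishii and Lions [IL]. The new device in Theorem A is to compose the two copies of the solution with functions having small, opposite corners at zero. This keeps both contact points off the free boundary. A formal maximum principle for the two-phase slope appears in [DS2].

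Theorem D applies reflection coupling [LR] to $\log u^+(x)+\log u^-(y)$.

Theorem C starts from a homogeneous pair for two different operators (compare [ST, FR]) and twists it into a spiral. The operator is then built from the Hessians of the solution, an idea of Nadirashvili and Vlăduţ [NV].

We use the theorem on sums [CIL, Theorem 3.2]. Let $U,V$ be continuous and $\Psi\in C^2$. Suppose that $U(x)+V(y)-\Psi(x,y)$ has a local maximum, and let $\mathbf A=D^2\Psi$ at that point. For every $\eta>0$ there are limiting superjets $(D_x\Psi,X)$ of $U$ and $(D_y\Psi,Y)$ of $V$ with
$$-(\eta^{-1}+\|\mathbf A\|)I\le\begin{pmatrix}X&0\\0&Y\end{pmatrix}\le\mathbf A+\eta\mathbf A^2. \tag{2}$$

Throughout, $\psi:\mathbb R^n\to[0,1]$ is a fixed smooth function with $\psi=0$ on $B_{1/2}$ and $\psi=1$ outside $B_{3/4}$.

## 2. The Lipschitz estimate

Call $w\in C(\overline B_1)$ *$m$-admissible* if the following two conditions hold.

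- (i) Condition (E) holds for some $F$ satisfying (F1)–(F3), with $K=m$ in both (E) and (F3).
- (ii) At no zero of $w$ in $B_1$ does a test function with slopes $(A,B)$ touch $w$ from above with $A<1-m$ and $B>1$, or from below with $A>1+m$ and $B<1$.

**Lemma 1 (decay of the Lipschitz excess).** *There are $C_0$ and $0<m_0\le1/(2C_0)$, depending only on $n,\lambda,\Lambda,\alpha$, with the following property. Suppose $0<m\le m_0$, $w$ is $m$-admissible, and*
$$w(x)-w(y)\le(1-C_0m)|x-y|+m\quad\text{on }\overline B_1.$$
*Then $w(x)-w(y)\le|x-y|+m/4$ on $\overline B_{1/2}$.*

*Proof.* Let $C_1=\max|\nabla\psi|$ and $C_2=C_1+3$. We will choose $\ell\in(0,1/4)$ below. Set $C_0=1+1/\ell$ and $m_0=\min\{1/(4C_2),1/(2C_0)\}$. Constants denoted by $C$ do not depend on $\ell$ or $m$. Define
$$h_\pm(t)=t\pm\frac m8\big(1-e^{-16C_2|t|}\big),\qquad \omega(r)=r-\frac{m\,r^{1+\alpha}}{(1+\alpha)\ell^{\alpha}}\quad(0\le r\le\ell).$$
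For $t\ne0$ we have $\frac12\le h_\pm'\le\frac32$ and $|h_\pm''|\le Cm$. For $t$ near $0$,
$$h_+(t)\ge t+C_2m|t|,\qquad h_-(t)\le t-C_2m|t|. \tag{3}$$
Also, $1-m\le\omega'\le1$ and $\omega''=-\alpha m\ell^{-\alpha}r^{\alpha-1}$.

For $x,y\in\overline B_1$ with $|x-y|\le\ell$, set
$$\Phi(x,y)=h_+(w(x))-h_-(w(y))-\omega(|x-y|)-m\psi(x).$$
It suffices to prove $\Phi\le m/4$. This gives the conclusion when $|x-y|\le\ell$, and the hypothesis gives it when $|x-y|\ge\ell$.

Suppose that the maximum of $\Phi$ exceeds $m/4$ and is attained at $(x,y)$. Put $r=|x-y|$. On the diagonal $\Phi\le m/4$, so $r>0$. The hypothesis gives
$$\Phi(x,y)\le m\big(\tfrac54-r/\ell-\psi(x)\big).$$
Hence $r<\ell$ and $x\in B_{3/4}$, so the maximum is interior. Put
$$e=(x-y)/r,\qquad q=\omega'(r)e,\qquad q_1=q+m\nabla\psi(x).$$

*Neither point is a zero of $w$.* Suppose $w(x)=0$. Then $h_+(w)\le\phi$ near $x$ for a $C^2$ function $\phi$ with $\phi(x)=0$ and $\nabla\phi(x)=q_1$. By (3),
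$$w\le\frac{\phi^+}{1+C_2m}-\frac{\phi^-}{1-C_2m}\quad\text{near }x.$$
The slopes of this test function satisfy
$$A\le\frac{1+C_1m}{1+C_2m}<1-m,\qquad B\ge\frac{1-(C_1+1)m}{1-C_2m}>1.$$
This contradicts (ii).

Suppose $w(y)=0$. In the same way, $w$ is touched from below at $y$ by a test function with slopes
$$A=\frac{|q|}{1-C_2m}\ge\frac{1-m}{1-3m}>1+m,\qquad B=\frac{|q|}{1+C_2m}<1.$$
This also contradicts (ii).

*The equation therefore holds at both points.* Apply (2) with $U=h_+(w)-m\psi$, $V=-h_-(w)$, $\Psi=\omega(|x-y|)$ and $\eta=r/4$. Here
$$\mathbf A=\begin{pmatrix}Z&-Z\\-Z&Z\end{pmatrix},\qquad Z=\omega''e\otimes e+\frac{\omega'}r(I-e\otimes e),\qquad\|Z\|\le\frac1r.$$
Thus $\|X\|,\|Y\|\le6/r$. Testing (2) on the vectors $(\xi,\xi)$ and $(e,-e)$ gives
$$X+Y\le0,\qquad (X+Y)e\cdot e\le4\omega''+2r(\omega'')^2\le2\omega''.$$

Consider a point where $w\ne0$, and let $h=h_\pm$. If $(\xi,M)$ is a jet of $h(w)$ there, the corresponding jet of $w$ is
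$$\frac1{h'}\Big(\xi,\ M-\frac{h''}{(h')^2}\,\xi\otimes\xi\Big).$$
By (i) and homogeneity, it follows that
$$F(X,x)\ge-Cmr^{\alpha-1},\qquad F(-Y,y)\le Cmr^{\alpha-1}.$$
Using (F3) and then (F1), we obtain
$$-Cmr^{\alpha-1}\le F(X,x)-F(-Y,x)\le\lambda\operatorname{tr}(X+Y)\le-2\lambda\alpha\ell^{-\alpha}mr^{\alpha-1}.$$
This is impossible if $\ell$ is small. ∎

Define
$$T_{b,z}u=\frac{u^+}{G(b,z)}-\frac{u^-}b,\qquad \operatorname{lip}v(z)=\limsup_{x\to z}\frac{|v(x)-v(z)|}{|x-z|}.$$
Note that
$$|T_{b,z}u(x)-T_{b,z}u(y)|=\frac{|u^+(x)-u^+(y)|}{G(b,z)}+\frac{|u^-(x)-u^-(y)|}{b}. \tag{4}$$

**Proposition 2.** *Let $C_*=2NC_0/(1-2^{-\alpha})$. Let $u$ be a solution near $\overline B_R(z)$, let $0<m\le m_0$ and $b>0$, and put $\mu=\min\{1,b,G(b,z)\}$. Assume that $K(R/\mu+(R/\mu)^\alpha)\le m$ and*
$$T_{b,z}u(x)-T_{b,z}u(y)\le|x-y|+mR\quad\text{on }\overline B_R(z). \tag{5}$$
*Then $\operatorname{lip}u^+(z)\le e^{C_*m}G(b,z)$. Moreover, $\operatorname{lip}u^-(z)\le b'$ whenever $G(b',z)\ge e^{C_*m}G(b,z)$.*

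*Proof.* Set $R_j=2^{-j}R$, $m_j=2^{-\alpha j}m$ and $b_0=b$. Define $b_{j+1}$ by
$$G(b_{j+1},z)=(1-C_0m_j)^{-N}G(b_j,z).$$
By (G1), both $b_j$ and $G(b_j,z)$ increase by a factor of at least $(1-C_0m_j)^{-1}$ at this step.

We prove (5) for $(b_j,m_j,R_j)$ by induction. Suppose it holds for $j$. By (4), the function
$$w(x)=R_j^{-1}\,T_{b_{j+1},z}u(z+R_jx)$$
satisfies the inequality assumed in Lemma 1, with $m_j$ in place of $m$.

We check that $w$ is $m_j$-admissible. In each phase, $u$ has been divided by a constant $c\ge\mu$. Hence (F2) gives
$$|F(D^2w,z+R_jx)|\le K\big(R_j/c+R_j|\nabla w|+(R_j/c)^\alpha\|D^2w\|^{1-\alpha}\big).$$
The new constant in (F3) is $KR_j^\alpha\le m_j$. This proves (i).

Suppose a test function with slopes $(A,B)$, where $B>1$, touches $w$ from above at a zero. Let $z'$ be the corresponding zero of $u$. By (B), (G1) and (G2),
$$A\,G(b_{j+1},z)\ge G(Bb_{j+1},z')\ge(1-m_j)G(b_{j+1},z).$$
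So $A\ge1-m_j$. The other half of (ii) is proved in the same way.

Lemma 1 now yields (5) for $j+1$, because $m_jR_j/4\le m_{j+1}R_{j+1}$.

Finally, $b_j$ increases to some $b_\infty$ with $G(b_\infty,z)\le e^{C_*m}G(b,z)$. For $R_{j+1}\le|x-z|\le R_j$, (4) and (5) give
$$|T_{b_\infty,z}u(x)-T_{b_\infty,z}u(z)|\le(1+2m_j)|x-z|.$$
Letting $j\to\infty$ proves both claims. ∎

**Proof of Theorem A.** Fix $R\le1/4$ with $K(R+R^\alpha)\le m_0$, and let $L=1+2\|u\|_\infty/(m_0R)$. Choose $b\ge L$ and $b'$ such that
$$G(b,0)\ge(1+K)L,\qquad G(b',0)=(1+K)^2e^{C_*m_0}G(b,0).$$
Let $z\in B_{1/2}$. By (G2), $G(\cdot,z)$ and $G(\cdot,0)$ differ by a factor of at most $1+K$. Thus $\mu=1$ and $|T_{b,z}u|\le m_0R/2$, so (5) holds with $m=m_0$. Proposition 2 gives
$$\operatorname{lip}u^+(z)\le G(b',0),\qquad\operatorname{lip}u^-(z)\le b'.$$
These bounds hold at every point of the convex set $B_{1/2}$, which proves the theorem. ∎

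## 3. Blow-ups and global solutions

**Proof of Theorem B.** Take $x_0=0$, and write $g=G(\cdot,0)$ and $T_b=T_{b,0}$. We treat both parts together.

In part 1, let $\beta$ be the infimum of those $b>0$ for which $T_bu$ is 1-Lipschitz near $0$. It is finite by Theorem A. If $\beta=0$, the first alternative holds. So assume $\beta>0$, and let $r_k\to0$.

In part 2 we have $K=0$. Theorem A, applied to $u(Rx)/R$, shows that $u$ is globally Lipschitz. Let $\beta$ be the infimum of those $b$ for which $T_bu$ is 1-Lipschitz on $\mathbb R^n$. We may assume $u^-\not\equiv0$, so that $\beta>0$. Let $r_k\to\infty$.

In both cases, let $u_0$ be a locally uniform limit of $u_k=u(r_k\,\cdot)/r_k$. Then $w=T_\beta u_0$ is 1-Lipschitz on $\mathbb R^n$ and $w(0)=0$. We show that $w$ is linear with slope one.

*Step 1: $u_0$ is a solution for $F(\cdot,0)$ and $g$, with $K=0$.* The equation is stable under uniform limits. To check (B), suppose that $a\phi^+-b\phi^-$ touches $u_0$ from below at a zero $z$, with $a>g(b)$. Choose $a'<a$ and $b'>b$ with $a'>g(b')$. Set
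$$\phi_1=\phi-|x-z|^2,\qquad\tilde\phi=\phi_1+L\phi_1^2,$$
with $L$ so large that $\mathcal M^-(D^2\tilde\phi)\ge1$ near $z$. Then $a'\tilde\phi^+-b'\tilde\phi^-$ touches $u_0$ strictly from below at $z$.

For suitable $t_k\to0$, the function $a'(\tilde\phi+t_k)^+-b'(\tilde\phi+t_k)^-$ touches $u_k$ from below at a point $z_k\to z$. For large $k$, this violates (E) if $u_k(z_k)\ne0$, and (B) otherwise. The other inequality in (B) is symmetric.

*Step 2: there are $x\ne y$ with $w(x)-w(y)=|x-y|$.* Suppose not. For $b<\beta$, set
$$E(b)=\max_{x,y\in\overline B_2}\big(T_bu_0(x)-T_bu_0(y)-|x-y|\big)\ge0,$$
attained at $(x_b,y_b)$. As $b\uparrow\beta$, every limit point of $(x_b,y_b)$ satisfies $w(x)-w(y)=|x-y|$. Hence $|x_b-y_b|\to0$. By (4),
$$E(b)\le C(\beta-b)|x_b-y_b|=o(\beta-b).$$
Since $g'(\beta)>0$, we can fix $b<b'<\beta$ and $m\in(E(b),m_0)$ such that
$$e^{C_*m}g(b)<g(b').$$

In part 1, fix a large $k$. For every $z$ close enough to $0$, Proposition 2 applies to $u$ in $B_{r_k}(z)$ with these $b$ and $m$, and
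$$e^{C_*m}G(b,z)<\min\{g(b'),G(b',z)\}.$$
Thus $\operatorname{lip}u^+\le g(b')$ and $\operatorname{lip}u^-\le b'$ near $0$. Splitting segments at a zero of $u$, we see that $T_{b'}u$ is 1-Lipschitz near $0$. This contradicts the definition of $\beta$.

In part 2, the same argument applies at any $z\in\mathbb R^n$ once $k$ is large. It makes $T_{b'}u$ globally 1-Lipschitz, which is again a contradiction.

*Step 3: $w$ is linear.* This step follows the idea of [DS2, Lemma 3.1]. By Step 2, $w$ has slope one along a segment, with direction $e$, say. Let $D$ be a component of $\{w\ne0\}$ that meets this segment.

In $D$, the function $w$ is $C^1$ and $\partial_ew$ belongs to the Pucci class [CC, §5.3]. By the strong maximum principle, $\partial_ew=1$ in $D$. Therefore $w=x\cdot e-c$ in $D$. Since $w$ vanishes on $\partial D$, the set $D$ is a half-space.

Write $l=x\cdot e-c$, and suppose first that $D=\{l>0\}$. In $\{l<0\}$, the function $v=\min(w,0)-l$ is nonnegative, because $w$ is 1-Lipschitz. It also satisfies $\mathcal M^-(D^2v)\le0$. If $v\not\equiv0$, the strong maximum principle and Hopf's barrier give $v\ge\eta|l|$ near a boundary point, for some $\eta\in(0,1)$. Then $g(\beta)l^+-(1-\eta)\beta l^-$ touches $u_0$ from below, contradicting (B).

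If $D=\{l<0\}$, use $v=l-w^+$ in $\{l>0\}$. Unless $v\equiv0$, the function $(1-\eta)g(\beta)l^+-\beta l^-$ touches $u_0$ from above, again contradicting (B).

So $w=l$, and $c=0$ because $w(0)=0$. This proves part 1.

*Step 4: part 2.* We use the flatness theorem of [DFS2], in the form stated in [DS2, §2]. It says that a viscosity solution of (1), with $f=0$, that is close enough in $L^\infty(B_1)$ to a two-plane function with slopes $(g(\beta),\beta)$ has as its free boundary in $B_{1/2}$ a $C^{1,\gamma}$ graph with uniformly bounded norm.

Apply this to $u_k$. The normal to $\Gamma(u)$ has $C^\gamma$ seminorm at most $Cr_k^{-\gamma}$ in $B_{r_k/2}$. Hence $\Gamma(u)$ is a hyperplane. On each side, $u$ is a solution of linear growth that vanishes on this hyperplane. The boundary $C^{1,\gamma}$ estimate, applied at large scales, shows that $u$ is affine on each side. Its slopes are those of $u_0$. ∎

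**Proof of the Corollary.** The hypotheses (H1)–(H3) of [DFS1], with $G$ unbounded, imply ours. So Theorems A and B apply.

If $u^-\ne o(|x-x_0|)$, a sequence of rescalings converges uniformly to a two-plane function. After a rotation, for any $\delta>0$ these rescalings eventually satisfy
$$\{x_n\le-\delta\}\subset\{u_k^+=0\}\subset\{x_n\le\delta\}\quad\text{in }B_1.$$
By [DFS1, Theorem 1.3], this implies $C^{1,\gamma}$ regularity in $B_{1/2}$ once $\delta$ is small in terms of the data and the Lipschitz constant. ∎

## 4. Rotation invariant operators

Unless stated otherwise, constants in this section depend only on $n,\lambda,\Lambda,\Lambda'$. For $x\ne y$, write
$$r=|x-y|,\qquad e=(x-y)/r,\qquad\mathcal R=I-2e\otimes e.$$

### 4.1. The reflection inequality

**Lemma 3.** *Let $u\in\mathcal A(\tau,s)$ and let $\varphi,\theta$ be $C^2$. Suppose that*
$$\log u^+(x)+\log u^-(y)-\varphi(|x-y|)-\theta(x,y)$$
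*has a finite local maximum at $(x,y)$. Suppose that at this point, for some $\gamma\in(0,1/r]$,*
$$\tfrac32\gamma\le\varphi'\le2\gamma,\quad|\varphi''|\le\frac{4\gamma}r,\quad|D\theta|\le\frac\gamma2,\quad\|D^2\theta\|\le\frac\gamma r,\quad\tau\le\frac1r,$$
*and $\gamma\min\{u^+(x),u^-(y)\}>s$. Let $\Theta$ be the matrix of the quadratic form $\xi\mapsto D^2\theta\,(\xi,\mathcal R\xi)\cdot(\xi,\mathcal R\xi)$. Then*
$$\mathcal M^+\big((4\varphi''+2(\varphi')^2)\,e\otimes e+\Theta\big)\ge-\frac Cr\big(|D\theta|+\tau\big). \tag{6}$$

The expression $4\varphi''+2(\varphi')^2$ vanishes for $\varphi=2\log r$. This explains the exponent $2$ in $Q$.

*Proof.* By (2), $\log u^+$ and $\log u^-$ have limiting superjets $(q_1,X)$ and $(q_2,Y)$, where
$$q_1=\varphi'e+D_x\theta,\qquad q_2=-\varphi'e+D_y\theta,\qquad\gamma\le|q_i|\le3\gamma.$$
Put $M_1=X+q_1\otimes q_1$ and $M_2=Y+q_2\otimes q_2$. Then $u^+(x)(q_1,M_1)$ is a limiting superjet of $u$ at $x$, and $-u^-(y)(q_2,M_2)$ is a limiting subjet at $y$. Both gradients have norm greater than $s$. Therefore
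$$H(M_1,q_1/|q_1|)\ge-3\tau\gamma,\qquad H(-M_2,-q_2/|q_2|)\le3\tau\gamma.$$

For small $\eta$, (2) gives $M_i\le(C\gamma/r)I$. Since also $\mathcal M^+(M_i)\ge-3\gamma/r$, we get $\|M_i\|\le C\gamma/r$. Both directions above lie within $C|D\theta|/\gamma$ of $e$. Hence
$$H(M_1,e)-H(-M_2,e)\ge-C(|D\theta|+\tau)/r.$$
The orthogonal map $-\mathcal R$ fixes $e$, so $H(-M_2,e)=H(-\mathcal RM_2\mathcal R,e)$. The left side is therefore at most $\mathcal M^+(M_1+\mathcal RM_2\mathcal R)$.

Now test (2) on $(\xi,\mathcal R\xi)$. Since $\xi-\mathcal R\xi=2(\xi\cdot e)e$, we get
$$X+\mathcal RY\mathcal R\le4\varphi''e\otimes e+\Theta+2\eta\|\mathbf A\|^2I.$$
Moreover,
$$q_1\otimes q_1+\mathcal Rq_2\otimes\mathcal Rq_2\le2(\varphi')^2e\otimes e+C\gamma|D\theta|I.$$
Adding these and letting $\eta\to0$ gives (6). ∎

### 4.2. Localization

We do not yet know that $Q$ is bounded, so we regularize it. For $0<\sigma'\le\sigma$, set
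$$\omega(r)=\sqrt{r^2+\sigma r}+\sigma',\qquad Q_\omega(x,y)=\frac{u^+(x)u^-(y)}{\omega(|x-y|)^2},\qquad J_\omega(\rho)=\max_{\overline B_\rho\times\overline B_\rho}Q_\omega.$$
The function $\omega$ is concave, with $\omega\ge r$ and $\omega'\ge1$. Direct computation gives
$$\frac1{2r+\sigma'}\le\frac{\omega'}\omega\le\frac1r,\qquad\frac{|\omega''|}{\omega'}=\frac{\sigma^2}{2r(r+\sigma)(2r+\sigma)},\qquad\omega\omega'\ge r+\frac\sigma2. \tag{7}$$

**Lemma 4.** *There is a constant $\ell\in(0,1/16)$ with the following property. Let $u\in C(\overline B_1)\cap\mathcal A(\tau,s)$, with $0<\tau\le4$, and let $\sigma'\le\ell$. Put*
$$J^*=\max\{Q(x,y):x,y\in\overline B_1,\ |x-y|\ge\ell\}.$$
*Then either*
$$J_\omega(1/2)\le\max\{e^{-\tau/2}J_\omega(1),\ e^{\tau/2}J^*\}, \tag{8}$$
*or there is a pair $(x,y)$ with $x\in B_{3/4}$ and $0<r<\ell$ such that*
$$Q_\omega(x,y)\ge e^{-4}J_\omega(1)>0,\qquad\min\{u^+(x),u^-(y)\}\le s\,\frac{\omega(r)}{\omega'(r)}. \tag{9}$$
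*In particular, (8) holds if $s=0$.*

*Proof.* We choose a large constant $A$, and then a small $\ell$ with $96A\ell\le1$. Suppose (8) fails. Then $J_\omega(1/2)>J^*$, so $J_\omega(1/2)$ is attained at a pair at distance less than $\ell$. Maximize
$$Q_\omega(x,y)\exp\big(\tau A|x-y|-\tau\psi(x)\big)$$
over $x,y\in\overline B_1$ with $|x-y|\le\ell$. The maximum is at least $J_\omega(1/2)$. Since (8) fails, a maximizer has $x\in B_{3/4}$ and $0<r<\ell$, and it satisfies the first inequality in (9).

Suppose that the second inequality in (9) fails. We apply Lemma 3 with
$$\gamma=\omega'/\omega,\qquad\varphi=2\log\omega-A\tau r,\qquad\theta=\tau\psi(x).$$
By (7), $\gamma\ge1/(3\ell)\ge8A\tau$ and $|\omega''|\le\omega'/r$. So the hypotheses of Lemma 3 hold if $\ell$ is small. We compute
$$4\varphi''+2(\varphi')^2=\frac{8\omega''}{\omega}-8A\tau\gamma+2A^2\tau^2\le-6\Big(\frac{|\omega''|}{\omega}+A\tau\gamma\Big).$$
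If $r\ge\sigma'$, then $\gamma\ge1/(3r)$. If $r\le\sigma'$, then (7) gives $|\omega''|/\omega\ge\gamma/(12r)\ge A\tau/(3r)$. In both cases the right side is at most $-2A\tau/r$.

Thus (6) gives $2\lambda A\tau/r\le C\tau/r$, with $C$ independent of $A$. This is false for large $A$. ∎

**Lemma 5.** *Let $u\in C(\overline B_1)\cap\mathcal A(4,s)$, and put*
$$S=\max_{x,y\in\overline B_1}(1-|x|)^2Q_\omega(x,y).$$
*If $S>4e^2\ell^{-2}\|u^+\|_\infty\|u^-\|_\infty$, then there are $x\ne y$, with $\overline B_{3r}(x)\subset B_1$, such that*
$$e^4Q_\omega(x,y)\ge\max\Big\{S,\ \max_{\overline B_{3r}(x)\times\overline B_{3r}(x)}Q_\omega\Big\},\qquad\min\{u^+(x),u^-(y)\}\le s\,\frac{\omega(r)}{\omega'(r)}. \tag{10}$$

*Proof.* Let $S$ be attained at $(x_0,y_0)$. Put $\rho=(1-|x_0|)/2$ and $Q_0=Q_\omega(x_0,y_0)=S/(4\rho^2)\ge S$. Then $Q_\omega\le4Q_0$ for pairs in $\overline B_\rho(x_0)$.

The lower bound on $S$ gives $\omega(|x_0-y_0|)<\ell\rho$. Hence $|x_0-y_0|<\ell\rho$ and $\sigma'<\ell\rho$. Apply Lemma 4 to $u(x_0+\rho\,\cdot)/\rho$, with parameters $\sigma/\rho$, $\sigma'/\rho$ and $\tau=4$. Inequality (8) would give
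$$Q_0\le\max\big\{4e^{-2}Q_0,\ e^2(\ell\rho)^{-2}\|u^+\|_\infty\|u^-\|_\infty\big\},$$
which is false. So (9) holds, and scaling back gives (10). ∎

### 4.3. Rigidity

**Lemma 6.** *If $u\in\mathcal A(0,0)$ in $\mathbb R^n$ and $Q$ attains a positive global maximum, then $u$ is a translate of a two-plane function.*

*Proof.* Let $Z$ be the set of maximizers. It is relatively closed in $\{x\ne y\}\subset\mathbb R^{2n}$. Consider a closed ball with centre $\mathbf c$ that meets $Z$ only at one boundary point $\mathbf z=(x,y)$. Write $\mathbf z-\mathbf c=(v_1,v_2)$ and $\zeta=v_1+\mathcal Rv_2$. We claim that $\zeta=0$.

Let $h=\exp(k|\mathbf z-\mathbf c|^2-k|\cdot-\,\mathbf c|^2)$, with $k>0$. The point $\mathbf z$ is the unique maximizer of $h$ on $Z$. So, as $t\downarrow0$, the function $\log Q+th$ has local maxima converging to $\mathbf z$. Apply Lemma 3 at these points, with $\varphi=2\log r$, $\gamma=1/r$ and $\theta=-th$. Dividing by $t$ and passing to the limit gives
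$$\mathcal M^+(-4k^2\zeta\otimes\zeta+4kI)\ge-Ck|\mathbf z-\mathbf c|/r.$$
Letting $k\to\infty$ proves the claim.

Thus, for each fixed $\xi\in\mathbb R^n$, the smooth vector field $(x,y)\mapsto(\xi,\mathcal R\xi)$ is orthogonal to every exterior-ball normal of $Z$. Bony's theorem [B, Théorème 2.1] states that a relatively closed set is invariant under any locally Lipschitz vector field with this property. The integral curves here are the lines $(x+t\xi,y+t\mathcal R\xi)$, up to their meeting with the diagonal.

Choose coordinates in which $\{x_n=0\}$ bisects one maximizing pair, with $x_n>0$ at the first point. Let $\bar x$ denote the reflection of $x$ in this hyperplane. We have shown that $(x,\bar x)\in Z$ whenever $x_n>0$.

For $x,z$ in the upper half-space, the inequality $Q(z,\bar x)\le Q(x,\bar x)$ reads
$$\frac{u(z)}{z_n}\le\frac{u(x)}{x_n}\Big(1+\frac{|x-z|^2}{4x_nz_n}\Big).$$
Exchanging $x$ and $z$ shows that $u/x_n$ has zero derivative. So it is a positive constant. The same argument applies in the lower half-space. ∎

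**Proof of Theorem D.** For part 1, note that (10) is impossible when $s=0$. Lemma 5 therefore bounds $S$, and we let $\sigma=\sigma'\to0$.

For part 2, let $J\equiv J_0>0$. Letting $\sigma=\sigma'\to0$ in (8) gives $J_0\le e^{\tau/2}J^*$ for every $\tau\in(0,4]$. Hence $J^*=J_0$, so $Q$ attains its maximum and Lemma 6 applies. The zero hyperplane passes through $0$ because $J(r)>0$ for all $r$.

For part 3, we have $J(r)=r^{d_++d_--2}J(1)$. This function is positive and nondecreasing, and it is finite by part 1. So $d_++d_-\ge2$. The case of equality follows from part 2. ∎

### 4.4. Proof of Theorem E

Constants may now depend on all the data in Theorem E. We use the standard interior Harnack inequality and gradient estimate for the two equations.

*Step 1: a large slope in one phase forces a large slope in the other.* We claim that for every $M\ge1$ there is $L(M)\ge1$ with the following property. If $d=\operatorname{dist}(x,\{u=0\})>0$ and $\overline B_{2d}(x)\subset B_1$, then
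$$u^\pm(x)\ge L(M)d\quad\Longrightarrow\quad\max_{\overline B_{2d}(x)}u^\mp\ge Md. \tag{11}$$

Rescale so that $x=0$ and $d=1$. Let $\phi=(|x|^{-k}-1)/k$, with $k$ so large that $\mathcal M^-(D^2\phi)>0$. For $t\ge t_0$, the function $t\phi$ is a strict subsolution in $B_2\setminus B_{1/2}$, and $-t\phi$ is a strict supersolution.

Suppose that $u(0)\ge L$, with $L$ large, and that $u\ge-M$ in $B_2$. Harnack's inequality and comparison give $u\ge cL\phi$ in $B_1\setminus B_{1/2}$. With $b=t_0+CM$, we also have $u\ge b\phi$ in $B_2\setminus B_1$. Indeed, a negative minimum of $u-b\phi$ would occur at an interior point of $\{u<0\}$, where the equation holds.

So $cL\phi^+-b\phi^-$ touches $u$ from below at a zero on $\partial B_1$. By (B), $cL\le g_2(b)$. With the signs reversed, we get $g_1(cL)\le b$ instead. Both inequalities fail for large $L$, which proves (11).

*Step 2: $Q$ is locally bounded.* Set $p=2$ in the fully nonlinear case. For every $s>0$ we have
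$$u\in\mathcal A(\|f\|_\infty s^{1-p},\,s). \tag{12}$$
Fix $s\ge1$ with $u\in\mathcal A(4,s)$, and put $M=32e^4s$. Given $\sigma>0$, choose $\sigma'\le\sigma$ so that $|u(x)-u(y)|<\sigma$ whenever $|x-y|\le\sigma'$.

Suppose that $S$ exceeds both the threshold in Lemma 5 and $2se^4L(M)$. Take $(x,y)$ as in (10). By symmetry, assume $u^-(y)\le s\omega/\omega'$. By (7),
$$e^{-4}S\le Q_\omega(x,y)\le\frac{2s\,u^+(x)}{2r+\sigma}.$$
Hence $u^+(x)\ge L(M)(2r+\sigma)$. The distance $d$ from $x$ to $\{u=0\}$ therefore satisfies $\sigma'\le d\le r$.

By (11), there is $y'\in\overline B_{2d}(x)$ with $u^-(y')\ge Md$. Since $\omega(2d)^2\le8d(2d+\sigma)$, we obtain
$$Q_\omega(x,y')\ge\frac{M\,u^+(x)}{8(2r+\sigma)}\ge2e^4Q_\omega(x,y).$$
This contradicts (10). So $S\le C$ independently of $\sigma$. Letting $\sigma\to0$ gives $J(7/8)\le C$.

*Step 3: the Lipschitz bound.* Let $x\in B_{1/2}$ have distance $d\in(0,1/8]$ from $\{u=0\}$. Step 2 and (11), with $M=1$, give $|u(x)|\le Cd$. Harnack's inequality and the interior gradient estimate then give $|\nabla u(x)|\le C$. If $d>1/8$, the interior estimate applies directly. Since $u$ is continuous, it is Lipschitz in $B_{1/2}$.

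*Step 4: blow-ups.* Translate the given zero to the origin, and let $J_0=\lim_{r\to0}J(r)$. Let $u_k\to u_0$ be a blow-up sequence, with Lipschitz constant $L_0$. We write $Q[v]$ and $J^*[v]$ for the quantities associated with a function $v$. Then $Q[u_0]\le J_0$ everywhere. If $J_0=0$, the function $u_0$ does not change sign.

Suppose $J_0>0$. By (12) and scaling, for any fixed $\tau,s>0$ we have $u_k\in\mathcal A(\tau,s)$ when $k$ is large. In particular, $u_0\in\mathcal A(0,0)$.

Choose $s$ with $sL_0<e^{-4}J_0/2$, and apply Lemma 4 to $u_k$ with $\sigma=\sigma'\to0$. A pair as in (9) would satisfy $Q_\omega\le sL_0$, which is impossible for small $\sigma$. So (8) holds, and in the limit
$$J_0\le\max\{e^{-\tau/2}J(r_k),\ e^{\tau/2}J^*[u_k]\}.$$
Letting $k\to\infty$ and then $\tau\to0$ gives $J^*[u_0]=J_0$. By Lemma 6 and $u_0(0)=0$, the blow-up is a two-plane function. ∎

## 5. The counterexample

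We prove Theorem C. Write $z=(x,y)\in\mathbb R^3\times\mathbb R^3$, $s=|x|$, $t=|y|$, and $\mathcal C=\{t\le s\}\setminus\{0\}$.

### Step 1: a homogeneous solution in a cone

For $d\le1$ close to $1$, let $\mu=\tan\frac{\pi}{2+d}$ and
$$V(z)=\frac{\operatorname{Im}(s+i\mu t)^{2+d}}{st}.$$
On $\{x\ne0\}$, this function is smooth, even and $d$-homogeneous. It is positive for $t<s$ and vanishes for $t=s$. Since $\Delta_xV=(sV)_{ss}/s$ and $\Delta_yV=(tV)_{tt}/t$, we have
$$\mathcal L(D^2V):=\Delta_xV+\mu^{-2}\Delta_yV=0.$$

For $d=1$, we have $V=3\sqrt3\,(s-t^2/s)$. By continuity in $d$ and homogeneity, there is $d_0<1$ such that, for $d\in[d_0,1]$,
$$P_1:=V_s/s>0,\qquad P_2:=V_t/t<0,\qquad V_{st}/t>0\qquad\text{on }\mathcal C. \tag{13}$$

Let $\mathcal H=D^2V$. We claim that for $z,z'$ in any fixed compact subset of $\mathcal C$,
$$\|\mathcal H(z)+\mathcal H(z')\|\ge c,\qquad\|\mathcal H(z)-\mathcal H(z')\|\ge c\min\{|z-z'|,|z+z'|\}. \tag{14}$$

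The two diagonal $3\times3$ blocks of $\mathcal H$ have eigenvalues $P_1,P_1,V_{ss}$ and $P_2,P_2,V_{tt}$. So $P_1$ and $P_2$ are their middle eigenvalues, which are 1-Lipschitz functions of the matrix. Comparing $\mathcal H(z)$ with $-\mathcal H(z')$ gives
$$\|\mathcal H(z)+\mathcal H(z')\|\ge P_1(z)+P_1(z').$$
This proves the first inequality.

For the second, set
$$\mathcal N=\mathcal H+(1-d)\operatorname{diag}(P_1I,P_2I).$$
Euler's identity gives $\mathcal N(z)z=0$. The matrix $\mathcal N(z)$ acts as $(2-d)P_1$ on $x^\perp\times\{0\}$, and as $(2-d)P_2$ on $\{0\}\times y^\perp$. If $y=0$, these two spaces have total dimension five. If $y\ne0$, the remaining $2\times2$ block has the nonzero entry $V_{st}$. In both cases $\ker\mathcal N(z)=\mathbb Rz$.

Put $\delta=\|\mathcal H(z)-\mathcal H(z')\|$. By compactness,
$$c\operatorname{dist}(z',\mathbb Rz)\le|\mathcal N(z)z'|=|(\mathcal N(z)-\mathcal N(z'))z'|\le C\delta.$$
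Up to sign, the directions of $z$ and $z'$ therefore differ by at most $C\delta$. So do their lengths, because $|z|^{d-2}=P_1(z)/P_1(z/|z|)$ and $|P_1(z)-P_1(z')|\le\delta$. This proves (14).

### Step 2: the spiral

Let
$$O_\theta(x,y)=(x\cos\theta-y\sin\theta,\ x\sin\theta+y\cos\theta).$$
Extend $V|_{\mathcal C}$ to a function $W$ on $\mathbb R^6$ by requiring $W\circ O_{\pi/2}=-W$. On $\{s=t\}\setminus\{0\}$ we have $V_s=-V_t>0$. So $W$ is $C^1$ away from the origin, with nonzero gradient on its zero set.

For small $\varepsilon>0$, define
$$\Psi(z)=O_{\varepsilon\log|z|}z,\qquad w=W\circ\Psi,\qquad\kappa=e^{\pi/(2\varepsilon)},\qquad k=\kappa^{2-d},\qquad u=kw^+-w^-,$$
with $w(0)=0$. For all $\rho>0$,
$$w(\rho\,O_{-\varepsilon\log\rho}z)=\rho^dw(z),\qquad w(\kappa z)=-\kappa^dw(z). \tag{15}$$
The first identity gives $\sup_{B_r}u^\pm=c_\pm r^d$ and $|\nabla u|\le C|z|^{d-1}$.

Away from the origin, the free boundary is smooth and $u_\nu^+=ku_\nu^-$ holds classically. No test function touches $u$ at the origin. Otherwise, since $u$ is even, one phase would have density one there, whereas each phase fills half of every sphere.

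The second identity in (15), together with the choice of $k$, gives
$$D^2u(z)=-D^2u(\kappa z)\quad\text{whenever }u(z)<0. \tag{16}$$
So every Hessian in the negative phase is the negative of a Hessian in the positive phase.

### Step 3: the operator

Take $\lambda=\mu^{-2}/2$ and $\Lambda=2$. Then $\mathcal M^+(M)\ge\mathcal L(M)+\lambda\|M\|$ for all $M$.

Call $M$ *balanced* if $\mathcal M^+(M)\ge0$ and $\mathcal M^+(-M)\ge0$. This property is preserved by real multiples and by orthogonal conjugation. With $c_0=\lambda/12$, we have
$$\mathcal L(M_0)=0,\quad\|M-M_0\|\le c_0\|M_0\|\quad\Longrightarrow\quad M\text{ is balanced}. \tag{17}$$

We claim that, for small $\varepsilon$, the matrices $D^2w(z)$ and $D^2w(z)\pm D^2w(z')$ are balanced for all $z,z'\in\{w>0\}$. By (15), we may assume $1=|z|\le|z'|$. Put $\zeta=\Psi(z)$, $\zeta'=\Psi(z')$ and
$$\mathcal H_\varepsilon=\big(D^2(V\circ\Psi)\big)\circ\Psi^{-1}.$$
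Then $D^2w(z)=\mathcal H_\varepsilon(\zeta)$ and $D^2w(z')=\mathcal H_\varepsilon(\zeta')$. The function $\mathcal H_\varepsilon$ is even, it is jointly smooth in $(\varepsilon,\zeta)$, and $\mathcal H_0=\mathcal H$. By (13) and (15), for $\varepsilon\le1$,
$$\|\mathcal H(\zeta)\|\ge c_1>0,\qquad\|\mathcal H_\varepsilon(\zeta')\|\le C|\zeta'|^{d-2}.$$

Fix $T>1$ with $CT^{d-2}\le c_0c_1/2$. On the compact set $\mathcal C\cap\{1\le|\cdot|\le T\}$, the even function $\mathcal H_\varepsilon-\mathcal H$ has supremum norm and Lipschitz constant $O(\varepsilon)$. For small $\varepsilon$, we can therefore apply (17) as follows.

- For $D^2w(z)$ itself, and for the sum and difference when $|z'|\ge T$, take $M_0=\mathcal H(\zeta)$.
- For $|z'|\le T$, take $M_0=\mathcal H(\zeta)\pm\mathcal H(\zeta')$. By (14), the error is at most $C\varepsilon\|M_0\|$.

This proves the claim.

Let $\Sigma=\{0\}\cup\{D^2u(z):u(z)\ne0\}$. By the claim and (16), the difference of any two elements of $\Sigma$ is balanced. Define
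$$F(M)=\inf_{A\in\Sigma}\mathcal M^+(M-A).$$
This infimum is finite, since
$$\mathcal M^+(M-A)\ge\mathcal M^-(M)+\mathcal M^+(-A)\ge\mathcal M^-(M).$$
As an infimum of translates of $\mathcal M^+$, the operator $F$ satisfies (F1). It vanishes on $\Sigma$, because differences of elements of $\Sigma$ are balanced. Hence $F(0)=0$ and $F(D^2u)=0$ in both phases. This proves Theorem C. ∎
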